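\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathcal D}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\vp}{\varphi}
\newcommand{\hV}{\widehat V}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}
\title[Contact Anosov flows with $C^2$ splitting]
{Rigidity for contact Anosov flows with $C^2$ splitting}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that if the stable and unstable subbundles of a $C^\infty$ contact Anosov flow
are $C^2$, then they are $C^\infty$. No assumption is made on the dimension, the
expansion rates, or the topology of the manifold. It follows that the classification of
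Benoist, Foulon, and Labourie holds for all contact Anosov flows with $C^2$ splitting,
as had been conjectured.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Contact Anosov flows and their invariant splitting}$\;$\\
Let $M$ be a closed connected manifold of dimension $2n+1$ with a $C^\infty$ contact
form $\alpha$. Let $X$ be the Reeb vector field of $\alpha$ and let $\vp^t$ be its flow.
We call $\vp^t$ a {\em contact Anosov flow} if there are a continuous invariant splitting
$$
TM=E^s\oplus \R X\oplus E^u
$$
and constants $0<\lambda\le\mu$ and $C$ such that
\begin{equation}\label{rates}
C^{-1}e^{\lambda t}|v|\le |D\vp^t v|\le Ce^{\mu t}|v|
\quad\text{for all } v\in E^u \text{ and } t\ge0,
\end{equation}
and the same inequalities hold for $D\vp^{-t}$ on $E^s$. We write
$E^{cs}=E^s\oplus\R X$ and $E^{cu}=E^u\oplus \R X$, and we denote the foliations tangent
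to these four subbundles by $W^s$, $W^u$, $W^{cs}$, $W^{cu}$. Since
$E^s\oplus E^u=\ker\alpha$, the subbundles $E^s$ and $E^{cs}$ have the same regularity,
and so do $E^u$ and $E^{cu}$.

Geodesic flows in negative curvature are contact Anosov flows. So are all Anosov geodesic
flows of Riemannian and Finsler metrics, whatever the sign of the curvature. For a
negatively curved locally symmetric space the splitting is analytic, but in general it is
only H\"older continuous.

\subsection{Regularity of the splitting and rigidity}$\;$\\
The expected characterization of the locally symmetric examples by regularity of the
splitting consists of two statements:

\smallskip
(A) A contact Anosov flow with $C^\infty$ splitting is algebraic, up to a time change.

(B) If the splitting of a contact Anosov flow is $C^2$, then it is $C^\infty$.
\smallskip

\noindent In dimension three, (A) is due to Ghys \cite{Gh} and (B) to Hurder and Katok
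\cite{HK}. After work of Kanai \cite{Ka} and of Feres and Katok \cite{FK} on geodesic
flows, Benoist, Foulon, and Labourie \cite{BFL} proved (A) in all dimensions.

In higher dimensions (B) is a folklore conjecture, see the introduction to \cite{GGP}.
The general results known so far require more derivatives. The arguments of \cite{BFL}
apply to a $C^k$ splitting, where $k$ grows with the dimension. Hasselblatt \cite{H92}
showed that a splitting whose regularity exceeds a threshold determined by the expansion
rates is $C^\infty$, and a Sobolev version of this was given in \cite{GGP}. The threshold
is arbitrarily large when the rates are far apart.

More is known for geodesic flows of negatively curved Riemannian metrics. Hamenst\"adt
\cite{Ham} proved that a $C^2$ splitting forces the Liouville measure to have maximal
entropy. Humbert \cite{Hu} used this to settle the problem near real and complex
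hyperbolic metrics. Katok's entropy conjecture is proved in the recent preprint \cite{O},
and together with \cite{Ham} this gives (B) for all negatively curved Riemannian metrics.
That route does not cover general contact flows, and we do not use it.

Our main result is the conjecture in its general form.

\begin{theorem}\label{main}
Let $\vp^t$ be a $C^\infty$ contact Anosov flow on a closed connected manifold. If the
subbundles $E^s$ and $E^u$ are $C^2$, then they are $C^\infty$.
\end{theorem}

The exponent $2$ cannot be lowered. Given $\epsilon>0$, every metric close enough to a
real hyperbolic one has $C^{2-\epsilon}$ splitting \cite{H94}, while the splitting is
$C^\infty$ only for locally symmetric metrics \cite{BFL,BCG}.

The classification in \cite{BFL} says that the conclusion of the next corollary holds for
every contact Anosov flow with $C^\infty$ splitting. Theorem \ref{main} therefore gives
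the following.

\begin{corollary}\label{cor}
Let $\vp^t$ be a $C^\infty$ contact Anosov flow with $C^2$ splitting. Then there is a
$C^\infty$ closed $1$-form $\gamma$ with $1+\gamma(X)>0$ such that the flow of
$X/(1+\gamma(X))$ is, up to finite covers, $C^\infty$ conjugate to the geodesic flow of a
closed locally symmetric manifold of negative curvature.
\end{corollary}

\subsection{Intermediate foliations}$\;$\\
For toral automorphisms, the bootstrap of regularity for a conjugacy needs an
irreducibility assumption \cite{KSW}. There is no such assumption in Theorem \ref{main},
because contact flows turn out to be irreducible in the following sense.

\begin{theorem}\label{irred}
Let $\vp^t$ be a $C^\infty$ contact Anosov flow on a closed connected manifold $M$, and
suppose that $E^s$ is $C^2$. Then there is no involutive $C^1$ subbundle $\D$ with
$E^{cs}\subsetneq\D\subsetneq TM$.
\end{theorem}

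The analogous statement fails for the suspension of a product of two Anosov
automorphisms, so the contact form has to enter the proof.

\subsection{Proof strategy}$\;$\\
The subbundle $E^{cs}$ is smooth along $W^{cs}$, so the task is to show that it is smooth
along $W^u$. We start from the idea that Kalinin, Sadovskaya, and Wang \cite{KSW}
introduced for conjugacies to toral automorphisms. They write the solution of a twisted
cohomological equation as a divergent series over {\em negative} iterates and give a
meaning to its derivatives as distributions. This controls the solution along the fast
directions, and a global property of the fast foliation then controls the remaining
directions.

In our setting the slope $B$ of $E^s$ along unstable leaves satisfies such an equation.
After sufficiently many differentiations the backward series converges. Its difference
with the corresponding derivative of $B$ is an invariant leafwise distribution $S$, which
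carries all the singularities of $B$. Two continuous derivatives of $B$ suffice to show
that $S$ is polynomial in the fastest direction. This produces a nonzero invariant
subbundle $V\subset E^u$ along which $E^{cs}$ is $C^\infty$. Here we use the affine
structure on the leaves given by Kanai's connection \cite{Ka}, see also \cite{GR}. The
convergence of high derivatives goes back to \cite{H92}, and $S$ is a relative of the
templates of Tsujii and Zhang \cite{TZ}.

The Diophantine property used in \cite{KSW} is not available, and we replace it by two
steps. First we show that the images of $V$ under stable holonomies span $E^u$. Otherwise
they would generate an intermediate foliation, contrary to Theorem \ref{irred}. That
theorem is proved by evaluating a Godbillon--Vey type integral in two ways: it is positive
by mixing, and it is zero by Bott's vanishing argument \cite{Bo}. The integrations by
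parts are modelled on those for invariant two-forms in \cite{BFL,Ham}, but we do not need
an invariant form. Second, we use short paths along $W^s$ and $V$ to gain a fixed fraction
of a derivative for $E^{cs}$, whatever its current regularity. This step follows the
pattern of H\"ormander's subelliptic estimate \cite{Ho}.

\section{Proof of Theorem \ref{main}}\label{sec main}

We put $\omega=d\alpha$ and orient $M$ by the invariant volume form
$\vol=\alpha\wedge\omega^n$. The subbundles $E^s$ and $E^u$ are Lagrangian in
$(\ker\alpha,\omega)$. The flow is mixing with respect to $\vol$ \cite{L}, and hence all
leaves of $W^s$ and of $W^u$ are dense \cite{P}. These leaves are simply connected. We
denote by $W^s_\delta(x)$ the ball of radius $\delta$ about $x$ in its stable leaf.

An object is {\em uniformly $C^\infty$ along} a foliation if its leafwise derivatives of
all orders exist and are continuous on $M$. Each of the four invariant subbundles is
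uniformly $C^\infty$ along its own foliation. See \cite{FH} for this background.

\subsection{H\"older spaces and foliation charts}\label{sec charts}
For non-integer $\rho>0$ we denote the norm of the H\"older space $C^\rho$ by
$\norm{\cdot}_\rho$. For $\rho>1$ this class is preserved, with bounds, by products,
compositions, inversion of diffeomorphisms, and solving ordinary differential equations.
In particular $\norm{g\circ\Phi}_\rho\le C\norm{g}_\rho$, where $C$ depends on
$\norm{\Phi}_\rho$. Let $\Delta_wg(u)=g(u+w)-g(u)$. For an integer $m>\rho$, a bounded
continuous function $g$ is $C^\rho$ if and only if
\begin{equation}\label{diff}
|\Delta_w^m g|\le C|w|^\rho\quad\text{for all small } w,
\end{equation}
and the corresponding norms are equivalent \cite{Tr}. Local estimates are understood to
hold on a slightly smaller ball. We shrink balls only a bounded number of times.

\begin{lemma}\label{interp}
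Let $g(u,q)$ be a $C^\sigma$ function on a ball, $\sigma>0$, whose $q$-derivatives of all
orders exist and are bounded. Then each of these derivatives is $C^\rho$ in $(u,q)$ for
every non-integer $0<\rho<\sigma$. Its norm is bounded in terms of the $C^\sigma$ norm of
$g$ and the suprema of finitely many $q$-derivatives.
\end{lemma}

\begin{proof}
After multiplying by a cutoff we may assume that $g$ has compact support. Its
Littlewood--Paley pieces $g_j$ satisfy $\sup|g_j|\le C2^{-j\sigma}$ and
$\sup|\partial_q^kg_j|\le C_k$. For $l<k$ the Landau--Kolmogorov inequality in $q$ gives
$\sup|\partial_q^lg_j|\le C2^{-j\sigma(1-l/k)}$. We take $k$ so large that
$\sigma(1-l/k)>\rho$ and use the Littlewood--Paley description of $C^\rho$ \cite{Tr}.
\end{proof}

Near any $x\in M$ we can choose $C^\infty$ coordinates $(p,q)\in\R^n\times\R^{n+1}$,
centered at $x$, in which the local unstable leaf of $x$ is $\{q=0\}$ and $E^{cs}$ is the
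graph of linear maps $A(p,q):\R^{n+1}\to\R^n$. The size of the charts and the bounds on
their derivatives of each order can be taken independent of $x$. The plaques of $W^{cs}$
are the graphs $p=h(u,q)$, where
\begin{equation}\label{h}
\partial_qh(u,q)=A(h(u,q),q),\qquad h(u,0)=u .
\end{equation}
If $E^{cs}$ is $C^\sigma$ with $\sigma>1$, then $\Psi(u,q)=(h(u,q),q)$ is a $C^\sigma$
diffeomorphism, and we call $(u,q)$ {\em foliation coordinates}. All $q$-derivatives of
$h$ are bounded. By Lemma \ref{interp},
\begin{equation}\label{hreg}
\partial_q^lh\in C^\rho\quad\text{for all $l$ and all non-integer } \rho<\sigma,
\end{equation}
with bounds independent of $x$. The same applies to $W^{cu}$.

From now on, except in Section \ref{sec irred}, we assume that $E^s$ and $E^u$ are $C^2$.

\subsection{Affine structure on unstable leaves}
The connection in the next lemma is that of Kanai \cite{Ka}. We include the proof because
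we need smoothness along the leaves.

\begin{lemma}\label{affine}
The leaves of $W^u$ carry a flow-invariant flat torsion-free connection $\nabla$, whose
local parallel frames can be chosen uniformly $C^\infty$ along $W^u$. The exponential map
$\exp_x:E^u_x\to W^u(x)$ is an affine diffeomorphism, it depends continuously on $x$ in
the $C^\infty$ topology on compact sets, and
$\vp^t\circ\exp_x=\exp_{\vp^tx}\circ D\vp^t$.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_n$ be the transverse coordinates of a $C^2$ foliation chart for
$W^{cu}$. By \eqref{hreg} with $\rho=3/2$, the derivative of the chart is uniformly
$C^\infty$ along the plaques, and hence so are the forms $df_i$. Since $df_i(X)=0$, there
is a unique $C^1$ vector field $Z_i$ in $\ker\alpha$ with $\iota_{Z_i}\omega=df_i$. As
$E^u$ is Lagrangian, the $Z_i$ form a frame of $E^u$. They commute, because their
brackets lie in $E^u$ and
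$$
\iota_{[Z_i,Z_j]}\omega=\mathcal L_{Z_i}df_j-\iota_{Z_j}\mathcal L_{Z_i}\omega
=d(Z_if_j)-\iota_{Z_j}d(df_i)=0 .
$$
If the $f_i$ are replaced by another system of transverse coordinates, then on each
plaque the frame changes by a constant matrix. So we can define $\nabla$ by declaring the
$Z_i$ parallel. It is invariant since the flow preserves $\alpha$ and $W^{cu}$.

The map $\exp_x$ has the stated properties on a ball of uniform size. The formula
$\exp_x=\vp^t\circ\exp_{\vp^{-t}x}\circ D\vp^{-t}$, with $t$ large, extends them to all
of $E^u_x$.
\end{proof}

If $Q$ is an object defined along $W^u(x)$ in terms of $E^u$, we write $Q_x(u)$ for the
parallel transport of $Q(\exp_xu)$ to $x$. Then $\nabla$ becomes the usual derivative on
the vector space $E^u_x$.

We say that a family of linear subspaces $U_x\subset E^u_x$, $x\in M$, is a
{\em parallel subbundle} if it is continuous, flow-invariant, and parallel along every
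unstable leaf.

\begin{lemma}\label{closed}
Suppose that a family of linear subspaces $U_x\subset E^u_x$ is flow-invariant and
parallel along unstable leaves, and that its union is closed in $E^u$. Then it is a
parallel subbundle. In particular, an intersection of parallel subbundles is a parallel
subbundle.
\end{lemma}

\begin{proof}
Each set $\{x:\dim U_x\ge k\}$ is closed and consists of unstable leaves, so it is empty
or equal to $M$. Thus the dimension is constant, and a closed family of constant
dimension is continuous.
\end{proof}

\subsection{The fast subbundle and the main steps}\label{sec steps}
We fix a periodic point $x_0$ of period $T$ and put $\Lambda=D\vp^T|_{E^u_{x_0}}$. Let
$\zeta$ be an eigenvalue of $\Lambda$ of the largest modulus, and let $v_0$ be a
corresponding complex eigenvector. We define $V$ to be the smallest parallel subbundle
whose fiber at $x_0$ contains $\operatorname{Re}v_0$ and $\operatorname{Im}v_0$. It exists
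by Lemma \ref{closed}, and it is nonzero. The first step is proved in Section
\ref{sec fast}.

\begin{proposition}\label{fast}
The subbundle $E^{cs}$ is $C^\infty$ along the lines $t\mapsto\exp_x(tv)$, where $x\in M$
and $v\in V_x$. For $|v|=1$ its derivatives of each order at $t=0$ are bounded
independently of $x$ and $v$.
\end{proposition}

For $y\in W^s(x)$, let $H_{x,y}$ be the holonomy of $W^{cs}$ along a path in $W^s(x)$ from
$x$ to $y$. It is a $C^2$ diffeomorphism between neighborhoods of $x$ in $W^u(x)$ and of
$y$ in $W^u(y)$, and its germ does not depend on the path. Its derivative
$P_{x,y}:E^u_x\to E^u_y$ satisfies
\begin{equation}\label{P}
P_{y,z}\circ P_{x,y}=P_{x,z}\quad\text{and}\quad
D\vp^t\circ P_{x,y}=P_{\vp^tx,\vp^ty}\circ D\vp^t .
\end{equation}
It depends continuously on $(x,y)$ as long as the leafwise distance is bounded. We set
$$
\hV_x=\operatorname{span}\{P_{x,y}^{-1}V_y:\ y\in W^s(x)\}\subset E^u_x .
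$$
The second step is proved in Section \ref{sec hull}.

\begin{proposition}\label{hull}
The family $\hV\oplus E^{cs}$ is an involutive $C^1$ subbundle of $TM$.
\end{proposition}

The third step is Theorem \ref{irred}, proved in Section \ref{sec irred}, and the last one
is proved in Section \ref{sec gain}.

\begin{proposition}\label{gain}
Suppose that $\hV=E^u$, and let $\theta=\lambda/(4\mu+2\lambda)$. Let $1<\rho<\sigma$ be
such that $\rho$, $\sigma$, and $\rho+\theta$ are not integers. If $E^{cs}$ is $C^\sigma$
on $M$, then it is uniformly $C^{\rho+\theta}$ along $W^u$.
\end{proposition}

We now deduce Theorem \ref{main}. Since $0\ne V\subset\hV$, Proposition \ref{hull} and
Theorem \ref{irred} show that $\hV=E^u$. Let $r\ge2$ be the supremum of those $\sigma$ for
which $E^{cs}$ is $C^\sigma$, and suppose that $r<\infty$. We choose $1<\rho<\sigma<r$ as
in Proposition \ref{gain} and with $\rho+\theta>r$. Then $E^{cs}$ is uniformly
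$C^{\rho+\theta}$ along both $W^u$ and $W^{cs}$.

Journ\'e's lemma \cite{J} states that a function which is uniformly $C^s$, with $s>1$ not
an integer, along two complementary continuous foliations with uniformly smooth leaves is
$C^s$. Hence $E^{cs}$ is $C^{\rho+\theta}$ on $M$, contradicting the definition of $r$.
Thus $E^s$ is $C^\infty$. Replacing $\alpha$ by $-\alpha$ reverses the flow and gives the
same for $E^u$.

\section{Proof of Proposition \ref{fast}}\label{sec fast}

\subsection{The backward series}
We fix a $C^\infty$ subbundle $F$ with $\ker\alpha=E^u\oplus F$. The map
$$
\ker\alpha\to(E^u)^*,\qquad z\mapsto\omega(z,\cdot)|_{E^u},
$$
is surjective with kernel $E^u$. Let $L^s$ and $L^F$ be its right inverses with images
$E^s$ and $F$. Then $B=L^s-L^F$ is a $C^2$ section of
$\operatorname{Hom}((E^u)^*,E^u)=E^u\otimes E^u$. Since $L^F$ is uniformly $C^\infty$
along $W^u$ and $E^s$ is the image of $L^F+B$, it suffices to prove the proposition for
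$B$.

We denote the push-forward of tensor fields by $\vp^t_*$. Since $L^s$ is invariant, $B$
satisfies the cohomological equation
$$
B-\vp^t_*B=R_t,\qquad\text{where }\ R_t=\vp^t_*L^F-L^F .
$$
The sections $R_t$ are uniformly $C^\infty$ along $W^u$, with bounds uniform in
$0\le t\le1$. Iterating, we get
\begin{equation}\label{series}
B-\vp^K_*B=\sum_{k=0}^{K-1}\vp^k_*R_1 .
\end{equation}
The $k$-th term involves $R_1$ at the negative iterate $\vp^{-k}x$, and the series need
not converge. However, $\nabla$ commutes with $\vp^k_*$, so \eqref{rates} gives
\begin{equation}\label{decay}
|\nabla^j\vp^k_*R_t|=|\vp^k_*\nabla^jR_t|\le C_j\,e^{(2\mu-j\lambda)k}
\quad\text{for }k\ge0,\ \ 0\le t\le 1 .
\end{equation}
We fix $N$ with $N\lambda>2\mu$. Then $G=\sum_{k\ge0}\nabla^N\vp^k_*R_1$ is uniformly
$C^\infty$ along $W^u$. On each unstable leaf we define the tensor-valued distribution
$$
S=\nabla^NB-G .
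$$
By \eqref{series}, $S$ is the limit of $\nabla^N\vp^K_*B$ as $K\to\infty$ through the
integers. By \eqref{decay}, $\nabla^N\vp^{K+t}_*B$ has the same limit for $0\le t\le1$.
Hence
\begin{equation}\label{Sinv}
\vp^t_*S=S\quad\text{for all }t\in\R .
\end{equation}
As before, $S_x$ denotes the corresponding distribution on $E^u_x$. Since $B$ and $G$ are
continuous on $M$, the pairing of $S_x$ with a fixed test function, taken in a continuous
local frame of $E^u$, depends continuously on $x$.

\subsection{Polynomial directions}
Let
$$
U_x=\{v\in E^u_x:\ \partial_v^kS_x=0\ \text{ for some }k\}.
$$
Directional derivatives commute, so $U_x$ is a linear subspace, and for each $x$ one value
of $k$ works for all $v\in U_x$. The family $U$ is parallel along unstable leaves, and it
is flow-invariant by \eqref{Sinv}.

\begin{lemma}\label{U}
The family $U$ is a parallel subbundle, and there is $k$ such that $\partial_v^kS_x=0$
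for all $x\in M$ and $v\in U_x$.
\end{lemma}

\begin{proof}
Let $x_1$ be a point where $\dim U_x$ takes its largest value $d$, and let $k$ work for
$x_1$. Consider the pairs $(x,\Pi)$, where $\Pi\subset E^u_x$ is a $d$-dimensional
subspace and $\partial_v^kS_x=0$ for all $v\in\Pi$. They form a closed subset of the
Grassmann bundle. Its projection to $M$ is closed and contains $W^u(x_1)$, so it equals
$M$. By maximality of $d$, we have $\Pi=U_x$ for each such pair. Thus $x\mapsto U_x$ has a
closed graph and is continuous.
\end{proof}

\begin{lemma}\label{top}
The vectors $\operatorname{Re}v_0$ and $\operatorname{Im}v_0$ lie in $U_{x_0}$.
\end{lemma}

\begin{proof}
We work on $E^u_{x_0}$. From each term $\vp^k_*R_1$ we subtract its Taylor polynomial of
degree $N-1$ at the origin. By \eqref{decay} the resulting series converges to a
$C^\infty$ function $\Gamma$ with $D^N\Gamma=G_{x_0}$. Then $\tilde B=B_{x_0}-\Gamma$ is
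$C^2$ and $D^N\tilde B=S_{x_0}$. By \eqref{Sinv},
$\tilde B-(\Lambda\otimes\Lambda)\,\tilde B\circ\Lambda^{-1}$ belongs to the space
$\mathcal P$ of polynomials of degree less than $N$. So the continuous function
$g=\partial_{v_0}^2\tilde B$ satisfies
$$
g-\zeta^{-2}(\Lambda\otimes\Lambda)\,g\circ\Lambda^{-1}\in\mathcal P .
$$
The eigenvalues $\zeta_i$ of $\zeta^{-2}\Lambda\otimes\Lambda$ have modulus at most $1$.
We write $g=(g_1,g_2,\dots)$ in a complex basis in which this operator is lower
triangular, and we show by induction that each $g_i$ is in $\mathcal P$.

If this holds for all $j<i$, then $g_i-\zeta_i\,g_i\circ\Lambda^{-1}\in\mathcal P$.
Iterating and adding a constant, we obtain
$$
g_i-\zeta_i^k\big(g_i\circ\Lambda^{-k}-g_i(0)\big)\in\mathcal P
\quad\text{for all }k\ge1 .
$$
Since $g_i$ is continuous at $0$ and $|\zeta_i|\le1$, these functions converge to $g_i$
uniformly on compact sets. Hence $g_i\in\mathcal P$.

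It follows that $\partial_{v_0}^2S_{x_0}=D^Ng=0$. As $S$ is real, the same holds for
$\bar v_0$. Therefore $\partial_v^3S_{x_0}=0$ for every $v$ in the span of $v_0$ and
$\bar v_0$.
\end{proof}

By the two lemmas and the minimality of $V$, we have $V\subset U$. So for $v\in V_x$,
$$
\partial_v^{\,k+N}B_x=(\partial_v^kG_x)(v,\dots,v)
$$
as distributions. The function $B_x$ is continuous and the right side is smooth, so this
identity holds on every line parallel to $v$. For $|v|=1$, the function $B_x$ and all
derivatives of the right side are bounded on the unit ball independently of $x$ and $v$.
By interpolation on a segment, the same is true for $\partial_v^jB_x(0)$ for every $j$.
This proves Proposition \ref{fast}.

\section{Proof of Proposition \ref{hull}}\label{sec hull}

\subsection{Regularity of $\hV$}
By \eqref{P}, the family $\hV$ is invariant under the flow and under the maps $P_{x,y}$.
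Hence it is invariant under every holonomy of $W^{cs}$ between unstable plaques.

Given $x\in M$, we choose $y_i\in W^s(x)$ and $v_i\in V_{y_i}$ such that the vectors
$P_{x,y_i}^{-1}v_i$ form a basis of $\hV_x$. Since $V$ and $P$ are continuous, these
vectors extend to continuous linearly independent sections of $\hV$ near $x$. So each set
$\{x:\dim\hV_x\ge k\}$ is open. It also consists of stable leaves, and as all these leaves
are dense, it is empty or equal to $M$. Thus $\hV$ is a continuous subbundle.

We extend $v_i$ to a parallel vector field on $W^u(y_i)$, which is tangent to $V$, and put
\begin{equation}\label{Z}
Z_i=H_{x,y_i}^*v_i .
\end{equation}
These are $C^1$ vector fields on a neighborhood of $x$ in $W^u(x)$, and they form a frame
of $\hV$ there. Hence $\hV$ is $C^1$ on each unstable leaf.

\subsection{Involutivity}

\begin{lemma}\label{transl}
For all $x\in M$, $u\in E^u_x$, and $v\in V_x$ we have $\hV_x(u+v)=\hV_x(u)$.
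\end{lemma}

\begin{proof}
Let $U'_x$ be the set of $v\in E^u_x$ such that $\hV_x(u+tv)=\hV_x(u)$ for all
$u\in E^u_x$ and $t\in\R$. This family of linear subspaces satisfies the assumptions of
Lemma \ref{closed}, so it is a parallel subbundle. By the minimality of $V$ it suffices to
show that the $C^1$ map $\Pi(u)=\hV_{x_0}(u)$, with values in a Grassmannian, has zero
derivative in the direction of $v_0$.

We regard $D\Pi(u)v_0$ as a linear map from $\Pi(u)$ to $E^u_{x_0}/\Pi(u)$, extending
scalars to $\mathbb C$. Differentiating the identity $\Pi(u)=\Lambda^k\Pi(\Lambda^{-k}u)$
gives
$$
\norm{D\Pi(u)v_0}\le
\norm{\Lambda^k}\,\norm{\Lambda^{-k}}\,|\zeta|^{-k}\,\norm{D\Pi(\Lambda^{-k}u)v_0}.
$$
The last factor is bounded, $\norm{\Lambda^k}\,|\zeta|^{-k}$ grows at most polynomially,
and $\norm{\Lambda^{-k}}$ decays exponentially. Hence $D\Pi(u)v_0=0$.
\end{proof}

The local flow of the field $Z_i$ in \eqref{Z} is the conjugate by $H_{x,y_i}$ of the flow
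of translations along $v_i$. By Lemma \ref{transl} and holonomy invariance, it preserves
$\hV$. Hence the brackets $[Z_i,Z_j]$ are tangent to $\hV$, and $\hV$ is involutive on
each unstable leaf.

In the $C^2$ foliation coordinates $(u,q)$ centered at $x$, holonomy invariance says that
$\hV\oplus E^{cs}$ is the product of $\hV|_{\{q=0\}}$ with $\R^{n+1}$. It is therefore
$C^1$ and involutive. This proves Proposition \ref{hull}.

\section{Proof of Theorem \ref{irred}}\label{sec irred}

In this section we assume only that $E^s$ is $C^2$. We will use the following observation
twice. Suppose that a $1$-form $\gamma$ and $2$-forms $\Omega_1,\dots,\Omega_n$ are given
at a point, and that each $\Omega_i$ vanishes on $E^{cs}\times E^{cs}$. We evaluate
$\gamma\wedge\Omega_1\wedge\dots\wedge\Omega_n$ on a basis formed by $n+1$ vectors of
$E^{cs}$ and $n$ vectors of $E^u$. Each $\Omega_i$ can take at most one vector of
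$E^{cs}$, and so:

\smallskip
$(*)$ {\em In every nonzero term, $\gamma$ is evaluated on $E^{cs}$ and each $\Omega_i$ on
$E^{cs}\times E^u$.}
\smallskip

\noindent Note that $\omega$ vanishes on $E^{cs}\times E^{cs}$.

\subsection{An integral identity}

\begin{lemma}\label{GV}
Let $\beta$ be a $C^1$ one-form on $M$ such that $d\beta$ vanishes on
$E^{cs}\times E^{cs}$, and let $\chi$ be the mean value of $\beta(X)$ with respect to
$\vol$. Then
$$
\int_M\beta\wedge(d\beta)^n=\chi^{n+1}\int_M\vol .
$$
\end{lemma}

\begin{proof}
For $0\le j\le n$ let $\Theta_j=(d\beta)^j\wedge\omega^{n-j}$. Approximating by smooth
objects in the $C^1$ topology, we obtain from Stokes' theorem that
\begin{equation}\label{stokes}
\int_Mdf\wedge\Theta_j=0\ \text{ for }f\in C^1(M),\qquad
\int_M\alpha\wedge\Theta_{j+1}=\int_M\beta\wedge\Theta_j\ \text{ for }j<n .
\end{equation}
Thus it suffices to prove that
\begin{equation}\label{step}
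\int_M\beta\wedge\Theta_j=\chi\int_M\alpha\wedge\Theta_j
\qquad\text{for }0\le j\le n .
\end{equation}

We define a continuous vector field $Y$ by $\Theta_j=\iota_Y\vol$, so that
$\gamma\wedge\Theta_j=\gamma(Y)\,\vol$ for any $1$-form $\gamma$. By $(*)$, we have
$\gamma(Y)=0$ whenever $\gamma$ vanishes on $E^{cs}$. Hence $Y=\alpha(Y)X+Y^s$ with
$Y^s\in E^s$. By Cartan's formula,
$$
(\vp^t)^*\beta-\beta=df_t+\int_0^t(\vp^\tau)^*(\iota_Xd\beta)\,d\tau,
\qquad\text{where }\ f_t=\int_0^t\beta(X)\circ\vp^\tau\,d\tau .
$$
The form $\iota_Xd\beta$ vanishes on $E^{cs}$, and $f_t$ is $C^1$. Using \eqref{stokes} we
get, for every $t$,
$$
\int_M\beta(Y)\,\vol=\int_M\big((\vp^t)^*\beta\big)(Y)\,\vol
=\int_M\alpha(Y)\cdot\beta(X)\circ\vp^t\;\vol+\int_M\beta(D\vp^tY^s)\,\vol .
$$
As $t\to\infty$, the last integral tends to $0$, and by mixing the preceding one tends to
$\chi\int_M\alpha(Y)\,\vol$. This is \eqref{step}.
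\end{proof}

\subsection{The Bott connection of an intermediate foliation}
Suppose that $\D$ is an involutive $C^1$ subbundle with $E^{cs}\subsetneq\D\subsetneq TM$,
and let $c\ge1$ be its codimension. We fix a $C^\infty$ subbundle complementary to $\D$
and a $C^\infty$ metric on it. Let $\nu$ be the $c$-form with kernel $\D$ that takes the
values $\pm1$ on the orthonormal frames of this complement. It is $C^1$ and is defined
locally up to sign. The sign will play no role.

We cover $M$ by finitely many $C^2$ foliation charts $(u,q)$ for $W^{cs}$. Since $\D$ is
involutive and contains the fields $\partial_{q_l}$, it is independent of $q$ in each
chart. Hence
$$
\nu=e^{g(u,q)}\nu_0,
$$
where $g$ is $C^1$ and $\nu_0$ is a $C^1$ form in the variables $u$ alone. Involutivity
also gives $d\nu_0=\xi\wedge\nu_0$ for a continuous $1$-form $\xi=\sum\xi_i(u)\,du_i$. So
in the $j$-th chart
$$
d\nu=\beta_j\wedge\nu,\qquad\text{where }\ \beta_j=dg+\xi .
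$$
For $Y\in\D$ we have $\iota_Yd\nu=\beta_j(Y)\,\nu$. Therefore the forms $\beta_j$ agree on
$\D$ over the intersections of the charts. We denote their common restriction to $E^{cs}$
by $\beta^{cs}$. In each chart $\beta^{cs}(\partial_{q_l})=\partial_{q_l}g$, so
$\beta^{cs}$ is closed on each leaf of $W^{cs}$.

\begin{lemma}\label{bott}
The section $\beta^{cs}$ of $(E^{cs})^*$ is $C^1$, and the mean value $\chi$ of
$\beta^{cs}(X)$ is positive.
\end{lemma}

\begin{proof}
Let $Y$ be a local $C^2$ section of $E^{cs}$, and let $e_1,\dots,e_c$ be a smooth
orthonormal frame of the complement with $\nu(e_1,\dots,e_c)=1$. Since
$\mathcal L_Y\nu=\iota_Yd\nu=\beta^{cs}(Y)\,\nu$, we have
$$
\beta^{cs}(Y)=-\sum_{i=1}^c\nu(e_1,\dots,[Y,e_i],\dots,e_c),
$$
and the right side is $C^1$.

Taking $Y=X$, we see that $\exp\int_0^t\beta^{cs}(X)\circ\vp^\tau d\tau$ is the Jacobian
of $D\vp^t$ on $TM/\D$. This bundle is a quotient of $E^u$, so the Jacobian is at least
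$C^{-1}e^{c\lambda t}$. Integrating its logarithm over $M$ and letting $t\to\infty$ gives
$\chi\ge c\lambda$.
\end{proof}

\subsection{Completing the proof}
The forms $\beta_j$ are only continuous, so we approximate them without changing their
restriction to $E^{cs}$. By Lemma \ref{bott} the functions $\partial_{q_l}g$ are $C^1$.
Hence the coefficients $\gamma_i=\partial_{u_i}g+\xi_i(u)$ of $du_i$ in $\beta_j$ have
continuous derivatives $\partial_{q_l}\gamma_i=\partial_{u_i}\partial_{q_l}g$. Let
$\gamma_i^k$ be the mollification of $\gamma_i$ at scale $1/k$ in the chart, and put
$$
\beta_j^k=\sum_l\partial_{q_l}g\,dq_l+\sum_i\gamma_i^k\,du_i .
$$
This is a $C^1$ form which equals $\beta^{cs}$ on $E^{cs}$. As $k\to\infty$, we have
$\beta_j^k\to\beta_j$ and
$$
d\beta_j^k(\partial_{q_l},\partial_{u_i})
=\partial_{q_l}\gamma_i^k-\partial_{u_i}\partial_{q_l}g\to0
$$
uniformly on compact subsets of the chart. Also $d\beta_j^k$ vanishes on
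$E^{cs}\times E^{cs}$. Thus $d\beta_j^k\to0$ on $E^{cs}\times TM$.

Let $\{\psi_j\}$ be a smooth partition of unity subordinate to the charts, and let
$\beta^k=\sum_j\psi_j\beta_j^k$. This $C^1$ form equals $\beta^{cs}$ on $E^{cs}$, so
Lemmas \ref{GV} and \ref{bott} give
\begin{equation}\label{positive}
\int_M\beta^k\wedge(d\beta^k)^n=\chi^{n+1}\int_M\vol>0\qquad\text{for all large }k,
\end{equation}
where $\chi$ does not depend on $k$.

On the other hand, let $Y\in E^{cs}$ and $w\in E^u$ be unit vectors at a point in the
support of $\psi_{j'}$. Since $\sum_j d\psi_j=0$ and the forms $\beta^k_j$ agree on $Y$,
$$
d\beta^k(Y,w)=\sum_j\psi_j\,d\beta_j^k(Y,w)
+\sum_jd\psi_j(Y)\,(\beta_j^k-\beta_{j'}^k)(w).
$$
This is bounded uniformly in $k$. If $w\in\D$ it tends to $0$ uniformly, because the forms
$\beta_j$ agree on $\D$. As $\D\ne E^{cs}$, at each point we can take an orthonormal basis
of $E^u$ whose first vector lies in $\D$. It now follows from $(*)$ that
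$\beta^k\wedge(d\beta^k)^n\to0$ uniformly on $M$. This contradicts \eqref{positive} and
proves Theorem \ref{irred}.

\section{Proof of Proposition \ref{gain}}\label{sec gain}

We show that a small translation in an unstable leaf is well approximated by a composition
of $n$ maps, each of which moves $E^{cs}$ only slightly in the $C^\rho$ norm. Constants
denoted by $C$ may depend on $\rho$ and $\sigma$, but not on the points, vectors, or small
parameters.

\subsection{Spanning at small scales}
Let $a=\mu/\lambda$, so that $\theta=1/(4a+2)$.

\begin{lemma}\label{span}
For any $x\in M$, $w\in E^u_x$, and $0<\delta<1$ there are points
$y_1,\dots,y_n\in W^s_\delta(x)$, unit vectors $v_i\in V_{y_i}$, and numbers $t_i$ such
that
$$
w=\sum_{i=1}^nt_i\,P_{x,y_i}^{-1}v_i\qquad\text{and}\qquad|t_i|\le C\delta^{-a}|w| .
$$
\end{lemma}

\begin{proof}
Since $\hV=E^u$, continuity of $V$ and $P$ and compactness of $M$ give $R\ge1$ such that
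every $w\in E^u_x$ has such a representation with $y_i\in W^s_R(x)$ and $|t_i|\le C|w|$.
We choose $t\ge0$ with $e^{\lambda t}\le C/\delta$ and
$\vp^t(W^s_R(\vp^{-t}x))\subset W^s_\delta(x)$. We represent $D\vp^{-t}w$, whose norm is
at most $C|w|$, at the point $\vp^{-t}x$, and then apply $D\vp^t$ using \eqref{P}. The
vectors $v_i$ are stretched by at most $Ce^{\mu t}\le C\delta^{-a}$.
\end{proof}

\subsection{Estimates for holonomies and translations}
We work in one of the charts $(p,q)$ of Section \ref{sec charts}. Our goal is to bound the
$C^{\rho+\theta}$ norm of
$$
b(p)=A(p,0)
$$
near the origin, independently of the chart.

Let $x=(u_0,0)$ be a point near the origin, and let $y\in W^s_\delta(x)$ with $\delta$
small. The unstable plaque through $y$ is a graph $q=Q_y(p)$, and we use $p$ as a
coordinate on it. Since $W^u$ is a $C^1$ foliation, $\sup|Q_y|\le C\delta$. The
derivatives of $Q_y$ of every order are bounded, so interpolation gives
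\begin{equation}\label{Q}
\norm{Q_y}_\rho\le C\delta^{1/2}.
\end{equation}
Let $b_y(p)=A(p,Q_y(p))$, and let $H_y$ be the holonomy $H_{x,y}$ written in these
coordinates. Its inverse sends $p$ to the first component of $\Psi^{-1}(p,Q_y(p))$. Hence
$H_y$ and $H_y^{-1}$ are bounded in $C^\rho$ and in $C^2$. For a unit vector $v\in V_y$,
let $\tau_v^t$ be the flow of its parallel extension, also written in the coordinate $p$.

\begin{lemma}\label{moves}
For small $\delta$ and $t$,
\begin{align}
\norm{H_y^{\pm1}-\Id}_\rho+\norm{b_y\circ H_y-b}_\rho&\le C\delta^{1/2},\label{m1}\\
\norm{\tau_v^t-\Id}_\rho+\norm{b_y\circ\tau_v^t-b_y}_\rho&\le C|t| .\label{m2}
\end{align}
\end{lemma}

\begin{proof}
Let $\kappa=Q_y\circ H_y$. By \eqref{Q} we have $\norm{\kappa}_\rho\le C\delta^{1/2}$. The
definition of the holonomy and \eqref{h} give $H_y(u)=h(u,\kappa(u))$ and
$b_y(H_y(u))=\partial_qh(u,\kappa(u))$. Also $h(u,0)=u$ and $\partial_qh(u,0)=b(u)$.
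Therefore
\begin{align*}
H_y(u)-u&=\int_0^1\partial_qh(u,s\kappa(u))\,\kappa(u)\,ds,\\
b_y(H_y(u))-b(u)&=\int_0^1\partial_q^2h(u,s\kappa(u))\,\kappa(u)\,ds .
\end{align*}
By \eqref{hreg}, both $\partial_qh$ and $\partial_q^2h$ are bounded in $C^\rho$. Together
with $H_y^{-1}-\Id=-(H_y-\Id)\circ H_y^{-1}$, this yields \eqref{m1}.

The derivatives of each order of the parallel field $v$ are bounded, which gives the
estimate for $\tau_v^t-\Id$. In affine coordinates on the plaque, $b_y$ is bounded in
$C^\sigma$. By Proposition \ref{fast}, its derivatives of all orders in the direction $v$
are bounded. So Lemma \ref{interp} shows that $\partial_vb_y$ is bounded in $C^\rho$. Now
\eqref{m2} follows from
$b_y\circ\tau_v^t-b_y=\int_0^t(\partial_vb_y)\circ\tau_v^s\,ds$.
\end{proof}

\subsection{Approximating a translation}
We identify $E^u_x$ with $\R^n$ using the chart. Given a small nonzero $w\in\R^n$, we put
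$$
\eta=|w|,\qquad\delta=\eta^{1/(2a+1)},\qquad\epsilon=\delta^{1/2}=\eta^\theta .
$$
We take $y_i$, $v_i$, and $t_i$ from Lemma \ref{span}. Then
\begin{equation}\label{ti}
|t_i|\le C\delta^{a+1}\le C\epsilon\qquad\text{and}\qquad
t_i^2\le C\delta^{2a+2}=C\eta\delta\le C\eta\epsilon .
\end{equation}
Let
$$
\Phi_i=H_{y_i}^{-1}\circ\tau_{v_i}^{t_i}\circ H_{y_i}\qquad\text{and}\qquad
\Phi=\Phi_n\circ\dots\circ\Phi_1 .
$$
Omitting the indices on $H$, $\tau$, and $y$, we have
\begin{align*}
\Phi_i-\Id&=(H^{-1}-\Id)\circ\tau\circ H+(\tau-\Id)\circ H+(H-\Id),\\
b\circ\Phi_i-b&=(b-b_y\circ H)\circ\Phi_i+(b_y\circ\tau-b_y)\circ H+(b_y\circ H-b).
\end{align*}
By Lemma \ref{moves} and \eqref{ti}, both expressions are $O(\epsilon)$ in $C^\rho$.
Telescoping over $i$, we obtain
\begin{equation}\label{Phi}
\norm{\Phi-\Id}_\rho+\norm{b\circ\Phi-b}_\rho\le C\epsilon .
\end{equation}

The map $\Phi_i$ is the time $t_i$ map of the vector field $H_{y_i}^*v_i$. This field is
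bounded in $C^1$ and equals $P_{x,y_i}^{-1}v_i$ at $u_0$. Hence
$\Phi(u_0)=u_0+w+O(\max_i t_i^2)$. We fix an integer $m>\rho+1$ and put
$e(u)=\Phi(u)-u-w$. Then \eqref{ti} and \eqref{Phi} imply
\begin{equation}\label{e}
\norm{e}_\rho\le C\epsilon\qquad\text{and}\qquad
|e(u)|\le C\eta\epsilon\ \text{ for }|u-u_0|\le m\eta .
\end{equation}
For the second inequality we used that $\rho>1$, so that $|De|\le C\epsilon$.

\subsection{Completing the proof}
Let $f(u)=b(u+w+e(u))-b(u+w)$. Then $\Delta_wb=(b\circ\Phi-b)-f$, and so by \eqref{diff}
and \eqref{Phi},
$$
|\Delta_w^{m+1}b(u_0)|\le C\epsilon\eta^\rho+|\Delta_w^mf(u_0)| .
$$
We write $b=b_1+b_2$, where $b_1$ is the Taylor polynomial of $b$ at $u_0$ of degree
$\lfloor\rho\rfloor$, and we split $f=f_1+f_2$ accordingly. The polynomial $b_1$ has
bounded coefficients, and
$$
f_1(u)=\int_0^1Db_1(u+w+se(u))\,e(u)\,ds .
$$
Hence $\norm{f_1}_\rho\le C\epsilon$, and $|\Delta_w^mf_1(u_0)|\le C\epsilon\eta^\rho$ by
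\eqref{diff}. The remainder satisfies $|Db_2(u)|\le C|u-u_0|^{\rho-1}$. So by \eqref{e},
$$
|f_2(u)|\le C\eta^{\rho-1}\cdot\eta\epsilon\qquad\text{for }|u-u_0|\le m\eta,
$$
and hence $|\Delta_w^mf_2(u_0)|\le C\epsilon\eta^\rho$. Altogether,
$$
|\Delta_w^{m+1}b(u_0)|\le C\epsilon\eta^\rho=C|w|^{\rho+\theta}
$$
for all $u_0$ near the origin and all small $w$. By \eqref{diff}, the function $b$ is
$C^{\rho+\theta}$ near the origin, with a bound independent of the chart. This proves
Proposition \ref{gain} and completes the proof of Theorem \ref{main}.

\end{document}
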